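# A measure successor of E₀ below ℓ₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\widehat E$ be the orbit equivalence relation of the free group of rank two acting on its profinite completion. We show that $\widehat E$ lies strictly between $E_0$ and $E_2\sim_B\mathbb R^{\mathbb N}/\ell_1$. This refutes the conjectured Hjorth–Kechris dichotomy for $E_2$. We then show that every Borel equivalence relation measure reducible to $\widehat E$ either is measure reducible to $E_0$ or contains a continuous copy of $\widehat E$. Thus $E_0$ has a successor among the countable Borel equivalence relations under measure reducibility, which answers a question of Conley and Miller. Finally, every Borel quasi-order embeds into the countable Borel equivalence relations strictly between $E_0$ and $E_2$.

## 1. Introduction

Write $\le_B$ for Borel reducibility. On $2^{\mathbb N}$, let $E_0$ be eventual equality, and let $x\,E_2\,y$ mean $\sum_{x_n\ne y_n}1/(n+1)<\infty$. The relation $E_2$ is bireducible with $\mathbb R^{\mathbb N}/\ell_1$, and it is not reducible to any countable Borel equivalence relation [Ka].

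A relation $E$ is *measure reducible* to $E'$, written $E\le_M E'$, if for every Borel probability measure on the domain of $E$ there is a conull Borel set $C$ with $E|C\le_B E'$. A countable Borel equivalence relation is *measure-hyperfinite* if it is measure reducible to $E_0$.

### Previous results

Dougherty and Hjorth [DH] proved that the relations $\mathbb R^{\mathbb N}/\ell_p$, $1\le p<\infty$, form a strictly increasing chain. Mátrai [Ma] found chains between any two of them, and Yin [Y] embedded $P(\mathbb N)/\mathrm{Fin}$ between any two of them.

The interval below $\ell_1$ was expected to be different. Hjorth [Hj] proved that a Borel equivalence relation $E\le_B E_2$ is either bireducible with $E_2$ or reducible to a countable Borel equivalence relation. Hjorth and Kechris conjectured that the second alternative can be improved to $E\le_B E_0$, so that nothing lies strictly between $E_0$ and $E_2$; see [HK1] and [Ka]. The analogous dichotomies hold for $E_1$ and $E_3$.

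Later work excluded natural counterexamples. The universal countable relation does not reduce to $\mathbb R^{\mathbb N}/\ell_2$ (Kechris; see [Th]). Wang [W] recently proved that the universal treeable relation does not reduce to $\mathbb R^{\mathbb N}/\ell_p$ for any finite $p$. Allison [Al] reduced every treeable countable relation to *some* action of the group $\ell_1$, but this does not give a reduction to $E_2$.

A second problem asks whether there are minimal countable relations above $E_0$. Conley and Miller [CM] proved that every basis for the non-measure-hyperfinite countable relations under $\le_M$ is uncountable. They left open the existence of a successor of $E_0$ in this order. Grebík and Lutz [GL] have approached that question through lossless expansion. To my knowledge, both problems have remained open.

### New results

Let $F$ be the free group on $a,b$ and let $G$ be its profinite completion. Define $\widehat E$ on $G$ by
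$$x\,\widehat E\,y\iff y\in Fx .$$
This is a treeable countable Borel equivalence relation.

**Theorem A.** $E_0<_B\widehat E<_B E_2$.

**Theorem B.** Let $E$ be a Borel equivalence relation on a Polish space with $E\le_M\widehat E$. Exactly one of the following holds:

1. $E\le_M E_0$.
2. There is a continuous injective reduction of $\widehat E$ to $E$.

In particular, $\widehat E$ is a successor of $E_0$ under measure reducibility.

**Theorem C.** There are countable Borel equivalence relations $E^A$, indexed by the Borel sets $A\subseteq2^{\mathbb N}$, such that $E_0<_B E^A<_B E_2$ and
$$A\subseteq B\iff E^A\le_B E^B\iff E^A\le_M E^B.$$
Consequently every Borel quasi-order, in particular $P(\mathbb N)/\mathrm{Fin}$, embeds between $E_0$ and $\mathbb R^{\mathbb N}/\ell_1$.

I do not prove that $\widehat E$ is a successor of $E_0$ under *Borel* reducibility. By Theorem B, however, any countable Borel equivalence relation strictly between them would be measure-hyperfinite without being hyperfinite.

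Theorem A rests on the mod 2 homology covers that Arzhantseva, Guentner and Špakula [AGS] used in coarse geometry. Its proof supplies one of the two lemmas needed for Theorem B.

### Standard facts

A relation is $\mu$-hyperfinite if it is hyperfinite on a $\mu$-conull Borel set. We use the following facts about countable Borel equivalence relations.

* **(F1)** Such a relation is hyperfinite if and only if it reduces to $E_0$. Hyperfiniteness pulls back under countable-to-one Borel homomorphisms. Every non-hyperfinite relation is strictly above $E_0$. See [JKL].
* **(F2)** A free action of a nonamenable group preserving a probability measure $\mu$ is not $\mu$-hyperfinite [JKL].
* **(F3)** Suppose that in each component of a locally finite Borel forest one can select, in a Borel way, a nonempty finite set of vertices, or one or two ends. Then its connectedness relation is hyperfinite [JKL].
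* **(F4)** Suppose that a relation is not $\nu$-hyperfinite and that $Y$ is an invariant $\nu$-conull Borel set. Then it is not $\mu$-hyperfinite for some ergodic quasi-invariant probability measure $\mu$ concentrated on $Y$. This follows from ergodic decomposition and Segal's theorem that hyperfiniteness on almost every component gives hyperfiniteness almost everywhere; see [CM, Part 1].

## 2. Proof of Theorem A

Write $|\gamma|$ for word length in $F$. Fix a decreasing sequence $(N_k)_{k\ge0}$ of finite-index normal subgroups of $F$ such that every finite-index subgroup contains some $N_k$. By residual finiteness, we may also require that $N_k$ contain no nontrivial element of length at most $2^{k+2}$.

Put $Q_k=F/N_k$ and let $\pi_k:G\to Q_k$ be the projection. The Cayley graph of $Q_k$ has edge set $I_k=Q_k\times\{a,b\}$, where $(q,s)$ joins $q$ to $sq$.

Let $F$ act on the finite set $Q_k\times(\mathbb Z/2)^{I_k}$ by
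$$s\cdot(q,v)=(sq,\ v+\delta_{(q,s)})\qquad(s=a,b).$$
This extends to a continuous action of $G$. Define the continuous map $h_k:G\to\{0,1\}^{I_k}$ by $x\cdot(1,0)=(\pi_k(x),h_k(x))$, and put
$$\rho_k(x,y)=2^{-k}\|h_k(x)-h_k(y)\|_1 .$$

**Lemma 2.1.**

(a) $\rho_k(x,\gamma x)\le2^{-k}|\gamma|$ for all $\gamma\in F$.

(b) If $\rho_k(x,y)\le1$ for all large $k$, then $x\,\widehat E\,y$.

*Proof.* Each generator changes one coordinate of $h_k$, which gives (a).

Let $\partial$ be the mod 2 boundary map from edges to vertices. The action preserves $\partial v+\delta_q$, so
$$\partial\bigl(h_k(x)+h_k(y)\bigr)=\delta_{\pi_k(x)}+\delta_{\pi_k(y)}.$$
If $\pi_k(x)\ne\pi_k(y)$, these are the only two vertices of odd degree in the edge set $h_k(x)+h_k(y)$. That edge set therefore contains a path between them.

Under the hypothesis of (b), for all large $k$ there is thus $\gamma_k\in F$ with $|\gamma_k|\le2^k$ and $\pi_k(y)=\gamma_k\pi_k(x)$. The element $\gamma_k^{-1}\gamma_{k+1}$ belongs to $N_k$ and has length at most $3\cdot2^k$, so it is trivial. Hence $\gamma_k$ is eventually a constant $\gamma$, and $y=\gamma x$. ∎

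By the lemma, $x\,\widehat E\,y$ if and only if $\sum_k\rho_k(x,y)<\infty$. Concatenating the vectors $2^{-k}h_k(x)$ therefore gives a continuous reduction of $\widehat E$ to $\mathbb R^{\mathbb N}/\ell_1$. There is no reverse reduction, since $\widehat E$ is countable. The action of $F$ on $G$ is free and preserves Haar measure, so (F1) and (F2) give $E_0<_B\widehat E$ and $\widehat E\not\le_M E_0$. This proves Theorem A. ∎

## 3. Two lemmas about measures

In this section and the next we prove the following.

**Theorem 3.1.** Let $\mu$ be an ergodic $F$-quasi-invariant Borel probability measure on $G$ for which $\widehat E$ is not $\mu$-hyperfinite. If $B$ is Borel and $\mu(B)>0$, there is a continuous injective reduction of $\widehat E$ to $\widehat E|B$.

Fix such a $\mu$. It has no atoms, since otherwise it would be concentrated on one orbit. It has full support, since the $F$-translates of any nonempty open set cover $G$.

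For a finite measure $m$, write $\gamma m$ for its pushforward under $\gamma\in F$. When $m(C)>0$, write $m[C]=m(\,\cdot\cap C)/m(C)$. The total variation distance between probability measures is
$$d(m,m')=1-(m\wedge m')(G),$$
where $m\wedge m'$ is the largest measure below both.

### Transport in three directions

**Lemma 3.2.** There are a nonnull Borel set $A\subseteq G$ and distinct letters $s_1,s_2,s_3\in\{a^{\pm1},b^{\pm1}\}$ with the following property. Let $W_i$ be the set of reduced words with rightmost letter $s_i$ and leftmost letter $s_i^{-1}$. For each $i$ and all probability measures $m,m'\ll\mu$ concentrated on $A$, there are measures $(\lambda_w)_{w\in W_i}$ such that
$$\sum_w\lambda_w=m,\qquad\sum_w w\lambda_w=m'.$$

*Proof.* We begin with a minimal-subtree argument in the style of Adams [Ad]. Each orbit is a tree, with edges $\{x,ax\}$ and $\{x,bx\}$. A nonnull set meets almost every orbit, and a null set misses almost every orbit.

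A nonempty family of pairwise intersecting subtrees of a locally finite tree has either a common vertex or a unique common end. Indeed, finite subfamilies have common vertices, so the closures have a common point in the end compactification. Two common ends would give a common line. By (F3) and ergodicity we obtain:

> **(H)** If almost every orbit is assigned, in a Borel way, a nonempty countable family of pairwise intersecting nonempty subtrees, then in almost every orbit the family has a common vertex.

Call a Borel set *convex* if its intersection with each orbit is connected or empty. Two nonnull convex sets have nonnull intersection. Otherwise, in almost every orbit we could select the point of the first that is nearest to the second, contrary to (F3). By (H), every countable intersection of nonnull convex sets is nonnull. Hence there is a nonnull convex set $C$ of least measure, and it is contained modulo null sets in every nonnull convex set.

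The vertices of degree at least three in $C$ form a nonnull set. Otherwise $C$ would meet almost every orbit in a finite path, a ray or a line, contrary to (F3). Choose distinct $s_1,s_2,s_3$ such that
$$A=\{x\in C:s_1x,\ s_2x,\ s_3x\in C\}$$
is nonnull.

Fix $i$. Let $H(x)$ be the component of $x$ after the edge $\{x,s_ix\}$ is deleted from its orbit. If $Y\subseteq A$ is nonnull, then almost every orbit contains $x_1,x_2\in Y$ with $H(x_1)\cap H(x_2)=\emptyset$. If not, then by ergodicity and (H), intersecting the sets $H(x)$, $x\in Y$, within each orbit gives a nonnull convex set. This set misses the nonnull subset $s_iY$ of $C$, a contradiction.

Now let $Y,Y'\subseteq A$ be nonnull. In almost every orbit there are such pairs $x_1,x_2\in Y$ and $x_1',x_2'\in Y'$. A subtree meeting both $H(x_1)$ and $H(x_2)$ contains the shortest path between them. So the disjoint subtrees $H(x_1')$ and $H(x_2')$ cannot both meet both of them. Almost every orbit therefore contains $x\in Y$ and $x'\in Y'$ with $H(x)\cap H(x')=\emptyset$. The path from $x$ to $x'$ begins with $x,s_ix$ and ends with $s_ix',x'$. Thus $x'\in W_ix$, and
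$$\mu(wY\cap Y')>0\quad\text{for some }w\in W_i.\tag{1}$$

Enumerate $W_i$ and start with the remainders $r=m$, $r'=m'$. At the word $w$, put $\lambda_w=r\wedge w^{-1}r'$, subtract $\lambda_w$ from $r$, and subtract $w\lambda_w$ from $r'$. The limiting remainders have equal mass and satisfy $wr\perp r'$ for every $w\in W_i$. If they were nonzero, the sets where their densities are positive would contradict (1). ∎

### Almost equivariant maps

**Lemma 3.3.** Let $Z$ be a nonempty finite $F$-set, and let $\mathcal M$ be a finite family of finite measures absolutely continuous with respect to $\mu$. There are continuous maps $\sigma_j:G\to Z$ such that, as $j\to\infty$:

(a) $\mu\{x:\sigma_j(\gamma x)\ne\gamma\sigma_j(x)\}\to0$ for every $\gamma\in F$;

(b) $m(\sigma_j^{-1}(z))\to m(G)/|Z|$ for all $m\in\mathcal M$ and $z\in Z$.

*Proof.* Fix $j\le J$. For $j\le k\le J$, select each coordinate of $h_k$ independently with probability $1-\exp(-2^{-k})$. The selected coordinates generate a finite clopen partition of $G$. Two points $x,y$ lie in the same piece with probability
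$$\kappa_J(x,y)=\exp\Bigl(-\sum_{k=j}^J\rho_k(x,y)\Bigr).$$
Assign independent uniform elements of $Z$ to the pieces, obtaining $\theta:G\to Z$. Put $\sigma(x)=x\cdot\theta(x)$, using the continuous extension of the action to $G$.

For $s=a,b$, Lemma 2.1(a) shows that the expected value of $\mu\{x:\sigma(sx)\ne s\sigma(x)\}$ is at most $2^{1-j}$.

Given the partition, $\sigma(x)$ and $\sigma(y)$ are uniform, and they are independent if $x,y$ lie in different pieces. So $m(\sigma^{-1}(z))$ has mean $m(G)/|Z|$ and variance at most $\iint\kappa_J\,dm\,dm$. Since $m$ has no atoms, almost all pairs $(x,y)$ are inequivalent. For these pairs, $\kappa_J(x,y)\to0$ as $J\to\infty$ by Lemma 2.1(b).

Choose $J$ so that all the variances are below $2^{-j}$. The sum of the two failure measures and the finitely many squared deviations has expectation $O(2^{-j})$. Let $\sigma_j$ be an outcome for which this sum is at most its expectation. This gives (b), and (a) for the generators. Quasi-invariance gives (a) for all $\gamma$. ∎

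## 4. The embedding

Take $A$, $s_i$ and $W_i$ from Lemma 3.2. By ergodicity, there are $\gamma_0\in F$ and a compact nonnull set $K\subseteq A\cap\gamma_0^{-1}B$. It suffices to embed $\widehat E$ into $\widehat E|K$. Fix a compatible metric on $G$.

### Finite approximations

Let $\tau_1=1$, $\tau_2=a$, $\tau_3=b$. For an $F$-set $Y$, let $\Theta(Y)$ be the graph on $Y\times\{0,1\}$ with an edge of colour $i$ from $(y,0)$ to $(\tau_iy,1)$, for each $y$ and $i$. Write $e^-$, $e^+$ and $i(e)$ for the initial vertex, terminal vertex and colour of an edge $e$. Paths and distances ignore orientation.

These graphs cover the theta graph, which has two vertices, three edges and fundamental group $F$. In any cover of it, each vertex meets exactly one edge of each colour. Put $\Theta_k=\Theta(Q_k)$ and $\Theta=\Theta(G)=\varprojlim\Theta_k$. We use four elementary properties.

* The vertices $(x,0),(y,0)$ are connected in $\Theta$ if and only if $x\,\widehat E\,y$.
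* The girth of $\Theta_k$ tends to infinity.
* For any finite cover $\Xi\to\Theta_k$ and all large $l$, the projection $\Theta_l\to\Theta_k$ factors through a component of $\Xi$. This holds because the $N_l$ are cofinal.
* If the images of $v,v'\in\Theta$ are at distance at most $r$ in infinitely many $\Theta_k$, then $\operatorname{dist}_\Theta(v,v')\le r$. Indeed, a single sequence of colours gives a connecting path for infinitely many $k$.

**Definition.** Let $M\ge1$ be an integer. An *$M$-state* on a finite cover $\Xi$ of the theta graph consists of:

* for each vertex $q$, a probability measure $m_q\ll\mu$ with closed support $K_q\subseteq K$;
* labels $w_e\in W_{i(e)}$ on some of the edges, the other edges being called *blank*;
* a spanning forest $T$ whose components, called *clusters*, have at most $M$ vertices.

For each labelled edge we require
$$w_em_{e^-}=m_{e^+}\quad\text{if }e\in T,\qquad d(w_em_{e^-},m_{e^+})<\frac1{40M}\quad\text{if }e\notin T.$$

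An $M$-state pulls back to an $M$-state on any finite cover of a component of $\Xi$.

The set $K_q$ approximates the image of $q$ under the embedding. The forest records the edges whose labels may no longer be erased. This device makes the limit map a reduction everywhere, and not just almost everywhere.

### Refinement

The first three steps below are related to Bowen's finite approximation of invariant measures for free groups [Bo].

**Lemma 4.1.** Suppose that $\Xi$ has girth greater than $M$ and carries an $M$-state. For every $\varepsilon>0$ there is a finite cover $\Xi'\to\Xi$ with a $4M^2$-state such that:

1. if $q'$ lies over $q$, then $K'_{q'}\subseteq K_q$ and $\operatorname{diam}K'_{q'}<\varepsilon$;
2. every lift of an edge of $T$ is labelled and belongs to $T'$;
3. every blank edge of $\Xi'$ belongs to $T'$;
4. every labelled lift of a labelled edge has the same label as that edge.

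*Proof.* Put $\delta=1/(40M)$ and $\eta=1/(480M^2)$.

**Step 1: couplings and cells.** For a blank edge $e$, apply Lemma 3.2 to $m_{e^-},m_{e^+}$ to get measures $\lambda_{e,w}$, $w\in W_{i(e)}$. For a labelled edge, put $\lambda_{e,w_e}=m_{e^-}\wedge w_e^{-1}m_{e^+}$, and $\lambda_{e,w}=0$ for $w\neq w_e$. In both cases
$$\sum_w\lambda_{e,w}\le m_{e^-},\qquad \sum_w w\lambda_{e,w}\le m_{e^+},\qquad \sum_w\lambda_{e,w}(G)>1-\delta.\tag{2}$$
For $e\in T$, the first two inequalities are equalities.

Fix a cluster $C$ and a root $r\in C$. Since $C$ is a tree, we can glue the couplings on its edges. This gives random points $(x_q)_{q\in C}$ such that $x_q$ has law $m_q$ and $x_{e^+}=\omega_ex_{e^-}$ on each edge of $C$. Here $\omega_e\in W_{i(e)}$, and $\omega_e=w_e$ if $e$ is labelled.

The labelling $\omega$ takes countably many values. It determines elements $g_q^\omega\in F$ with $x_q=g_q^\omega x_r$. Almost surely $x_r$ belongs to
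$$K^\omega=\bigcap_{q\in C}(g_q^\omega)^{-1}K_q.$$

Call the fibres of $\pi_l$ the *cells of level $l$*. They are permuted by $F$. Write $P_l(x)$ for the cell containing $x$. By martingale convergence, every finite measure $\nu\ll\mu$ satisfies
$$d\bigl(\nu[P_l(x)],\mu[P_l(x)]\bigr)\to0\quad\text{for }\nu\text{-almost every }x.\tag{3}$$

For a cluster labelling $\omega$ and a cell $P$, call $(\omega,P)$ *good* if $\mu(P\cap K^\omega)>0$ and
$$d\bigl(g_q^\omega(\mu[P\cap K^\omega]),\ \mu[g_q^\omega P]\bigr)<\eta\qquad\text{for all }q\in C.$$
For a word $w$, call $(w,P)$ *good* if $d(w(\mu[P]),\mu[wP])<\eta$.

Apply (3) to the countably many measures $\mu|K^\omega$ and $g^{-1}\mu$, $g\in F$. It follows that we can fix a level $l$ such that:

* cells have diameter less than $\varepsilon$;
* for each cluster, $(\omega,P_l(x_r))$ is good with probability greater than $1-\delta/2$;
* for each $e\notin T$, we have $\sum_{(w,P)\text{ good}}\lambda_{e,w}(P)>1-\delta$.

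**Step 2: copies of the clusters.** Let $L$ be a sufficiently large integer, and take $L$ disjoint copies of each cluster. Assign a good pair $(\omega,P)$ to each copy, so that the empirical distribution of these pairs is within $\ell_1$-distance $\delta$ of the law of $(\omega,P_l(x_r))$.

In a copy with pair $(\omega,P)$, label the edges by $\omega$. Give the copy of $q$ the cell $g_q^\omega P$ and the measure $g_q^\omega(\mu[P\cap K^\omega])$. Condition 1 holds, and the labels transport these measures exactly. If $n_q(P)$ is the number of copies of $q$ with cell $P$, then
$$\sum_P|n_q(P)-Lm_q(P)|\le\delta L.\tag{4}$$

**Step 3: most of the other edges.** Fix $e\notin T$. For each good $(w,P)$, make $\lfloor L\lambda_{e,w}(P)\rfloor$ requests for an edge labelled $w$, from a copy of $e^-$ with cell $P$ to a copy of $e^+$ with cell $wP$. For large $L$ there are at least $(1-\delta)L$ requests.

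By (2), at most $Lm_{e^-}(P)$ requests start at any given cell $P$, and at most $Lm_{e^+}(P)$ end there. By (4), after discarding at most $2\delta L$ requests we can realize the rest by disjoint edges. We obtain a matching of at least $(1-3\delta)L$ labelled edges over $e$. If such an edge goes from $u$ to $v$ and has label $w$, goodness gives
$$d(wm'_u,m'_v)<3\eta=\frac1{40\cdot4M^2}.$$

**Step 4: completing the cover.** For each $e\notin T$, pair the unmatched copies of $e^-$ arbitrarily with the unmatched copies of $e^+$. Call these pairs *gaps*. There are at most $3\delta L$ gaps over $e$. Call a copy of a cluster *dirty* if it contains an endpoint of any gap.

Each cluster meets at most $3M$ edges outside $T$. By the girth assumption, none of them has both endpoints in that cluster. Each cluster therefore has at most $9M\delta L$ dirty copies.

Process the gaps one at a time. Given a gap $(u,v)$ over $e$, choose a labelled edge $(u',v')$ over $e$ whose endpoints lie in copies that are neither dirty nor previously *used*. Delete this edge, insert the blank edges $(u,v')$ and $(u',v)$, and declare the copies containing $u'$ and $v'$ used.

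This choice is always possible. Each cluster has at most $9M\delta L$ used copies throughout the process. So at most $36M\delta L$ of the edges built over $e$ in Step 3 touch a dirty or used copy, including those already deleted. Since $3\delta+36M\delta<1$, some edge remains available.

There is now a perfect matching over every edge of $\Xi$, so we have a cover $\Xi'$. Let $T'$ consist of the edges in the copies of the clusters together with the blank edges. Each blank edge joins a dirty copy to a used copy. Each used copy meets exactly one blank edge, and each dirty copy meets at most $3M$. Thus $T'$ is a forest whose components have at most $M+3M^2\le4M^2$ vertices. Conditions 2–4 hold by construction. ∎

### Separation

**Lemma 4.2.** Given an $M$-state on $\Xi$ and $n\in\mathbb N$, there are clopen sets $D_q$ with $m_q(D_q)>0$ such that replacing every $m_q$ by $m_q[D_q]$ gives an $M$-state, and
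$$|\gamma|\le n\ \text{ and }\ \gamma D_q\cap D_{q'}\ne\emptyset\quad\Longrightarrow\quad\operatorname{dist}_\Xi(q,q')\le|\gamma|.\tag{5}$$

*Proof.* We first build a finite $F$-set, as in Stallings' proof of M. Hall's theorem [St]. Delete the blank edges of $\Xi$. Replace each labelled edge $e$ by a path from $e^-$ to $e^+$ that reads $w_e$ from right to left. A step reading $s$ reads $s^{-1}$ when traversed backwards. Call the resulting graph $\Delta$.

The steps leaving any vertex of $\Delta$ read distinct letters. At a new vertex this holds because $w_e$ is reduced. At an old vertex, the path of colour $i$ starts with $s_i$, from either of its ends.

Attach trees at the missing letters to make $\Delta$ part of a Schreier graph of $F$. A reduced path between two vertices of $\Delta$ cannot enter an attached tree. Let $Z$ be the finite set of vertices within distance $n$ of $\Delta$, and extend the partial permutations $a,b$ of $Z$ to permutations. In the resulting $F$-set, $w_ee^-=e^+$ for every labelled edge. Moreover, for vertices $q,q'$ of $\Xi$,
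$$|\gamma|\le n\ \text{ and }\ \gamma q=q'\quad\Longrightarrow\quad\operatorname{dist}_\Xi(q,q')\le|\gamma|.\tag{6}$$

For labelled $e$, put $\lambda_e=m_{e^-}\wedge w_e^{-1}m_{e^+}$. Apply Lemma 3.3 to $Z$ and the measures $m_q,\lambda_e$, obtaining maps $\sigma_j$.

Let $R(q)$ be the component of $q$ in the forest of labelled edges of $T$. For $r\in R(q)$, let $g_{qr}\in F$ be the element read along the path from $q$ to $r$ in this forest, so that $g_{qr}q=r$ in $Z$. Define the clopen sets
$$D_{j,q}=\{x:\sigma_j(\gamma g_{qr}x)=\gamma r\ \text{ for all }r\in R(q)\text{ and }|\gamma|\le n\}.$$
If $|\gamma|\le n$, $x\in D_{j,q}$ and $\gamma x\in D_{j,q'}$, then $\gamma q=\sigma_j(\gamma x)=q'$. So (6) gives (5).

By Lemma 3.3(a), $D_{j,q}$ differs from $\sigma_j^{-1}(q)$ by a set whose $\mu$-measure tends to zero. For labelled $e$, the same holds for $w_e^{-1}D_{j,e^+}$ and $\sigma_j^{-1}(e^-)$. Hence, by Lemma 3.3(b),
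$$m_q(D_{j,q})\to\frac1{|Z|},\qquad \lambda_e(D_{j,e^-}\cap w_e^{-1}D_{j,e^+})\to\frac{\lambda_e(G)}{|Z|}.$$
It follows that
$$1-d\bigl(w_e(m_{e^-}[D_{j,e^-}]),\,m_{e^+}[D_{j,e^+}]\bigr)\ \ge\ \frac{\lambda_e(D_{j,e^-}\cap w_e^{-1}D_{j,e^+})}{\max\{m_{e^-}(D_{j,e^-}),\,m_{e^+}(D_{j,e^+})\}}\ \longrightarrow\ \lambda_e(G).$$
Since $\lambda_e(G)=1-d(w_em_{e^-},m_{e^+})$, the strict inequalities required of an $M$-state persist for large $j$.

For labelled $e\in T$, we have $g_{e^-r}=g_{e^+r}w_e$, and so $w_eD_{j,e^-}=D_{j,e^+}$. The required equalities therefore persist as well. Take $D_q=D_{j,q}$ with $j$ large. ∎

### Proof of Theorem 3.1

Start with the $1$-state on $\Theta_0$ in which every $m_q$ is $\mu[K]$, all edges are blank, and $T$ has no edges. Given the state at stage $n-1$, form stage $n$ as follows.

1. Pull it back to some $\Theta_k$ of sufficiently large girth.
2. Apply Lemma 4.1 with $\varepsilon=1/n$.
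3. Pull the result back to some $\Theta_{k_n}$, $k_n>k$, along a factorization of $\Theta_{k_n}\to\Theta_k$.
4. Apply Lemma 4.2 with parameter $n$.

For $v\in\Theta$, let $K_v^n$ be the support attached to its image at stage $n$. These nonempty compact sets decrease, and their diameters tend to zero uniformly in $v$. They define a continuous map $\varphi:G\times\{0,1\}\to K$ by
$$\{\varphi(v)\}=\bigcap_nK_v^n .$$

Let $e$ be any edge of $\Theta$. If its image is blank at a stage $n\ge1$, then that image belongs to the forest, so the images of $e$ are labelled at all later stages. By condition 4 of Lemma 4.1, the label of $e$ is therefore eventually a constant $w$. For large $n$, the sets $wK^n_{e^-}$ and $K^n_{e^+}$ intersect, because they carry probability measures at distance less than one. Hence $w\varphi(e^-)=\varphi(e^+)$. Thus connected vertices have $\widehat E$-equivalent images.

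Conversely, suppose that $\gamma\varphi(v)=\varphi(v')$. By (5), the images of $v,v'$ in $\Theta_{k_n}$ are at distance at most $|\gamma|$ for all large $n$. So $\operatorname{dist}_\Theta(v,v')\le|\gamma|$. The case $\gamma=1$ shows that $\varphi$ is injective.

The map $x\mapsto\gamma_0\varphi(x,0)$ is the required embedding. ∎

### Proof of Theorem B

The alternatives exclude each other because $\widehat E\not\le_M E_0$.

Suppose that $E\not\le_M E_0$, and let the measure $\nu$ witness this. Let $f$ be a Borel reduction of $E|X_0$ to $\widehat E$, where $X_0$ is a $\nu$-conull Borel set. Then $\widehat E$ is not $f_*\nu$-hyperfinite.

By Jankov–von Neumann uniformization, $f$ has a measurable right inverse $g:f(X_0)\to X_0$. It is an injective reduction of $\widehat E|f(X_0)$ to $E$. By Lusin's theorem, there are compact sets $B_n\subseteq f(X_0)$ with $f_*\nu$-conull union such that each $g|B_n$ is continuous.

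Apply (F4) to $F\cdot\bigcup_nB_n$. We obtain a measure $\mu$ as in Theorem 3.1 with $\mu(B_n)>0$ for some $n$. Embed $\widehat E$ into $\widehat E|B_n$ and compose with $g$. ∎

## 5. Proof of Theorem C

We use products of an amenable group with a free product of finite cyclic groups, as Hjorth and Kechris did in [HK2]. The actions are chosen so that the method of Section 2 applies. Notation in this section is independent of Sections 2–4.

### The relations

Let $p_0,p_1,\dots$ be the odd primes, and put $C_i=\mathbb Z/p_i$. For $S\subseteq\mathbb N$, let $\Gamma_S$ be the free product of the $C_i$, $i\in S$. The group $\Gamma=\Gamma_{\mathbb N}$ is residually finite.

For a finite quotient $H$ of $\Gamma$, consider the bipartite graph with vertex set $H\sqcup\bigsqcup_i(C_i\backslash H)$ and an edge $(z,i)$ joining $z$ to $C_iz$. Let $\Gamma$ act on pairs $(z,v)$, where $z\in H$ and $v$ is a finitely supported mod 2 vector indexed by the edges, by
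$$g(z,v)=(gz,\ v+\delta_{(z,i)}+\delta_{(gz,i)})\qquad(g\in C_i).$$
This formula defines an action of each $C_i$, hence of $\Gamma$, and it preserves $\partial v+\delta_z$. All but finitely many $C_i$ have trivial image in $H$ and so act trivially. The orbit of $(1,0)$ is therefore finite.

Recursively choose decreasing finite-index normal subgroups $L_k$ of $\Gamma$, with quotients $H_k=\Gamma/L_k$, such that:

* $L_k$ contains no nontrivial product of at most $2^{k+2}$ elements of $C_0\cup\dots\cup C_{k+1}$;
* $L_{k+1}$ fixes $(1,0)$ in the action associated with $H_k$.

For $u\in H_{k+1}$, let $\bar u$ be its image in $H_k$, and define $h_k(u)$ by $u(1,0)=(\bar u,h_k(u))$.

Let $X=\prod_kH_k$, with Haar measure $m$, and let $\Lambda=\bigoplus_kH_k$. The group $\Gamma\times\Lambda$ acts by
$$(\gamma,\lambda)\cdot x=(\gamma x_k\lambda_k^{-1})_k .$$
The action preserves $m$, and it is free because the $L_k$ decrease to $\{1\}$. The action of $\Lambda$ is ergodic and hyperfinite. Let $R_S$ be the orbit relation of $\Gamma_S\times\Lambda$. Define $R$ on $P(\mathbb N)\times X$ by
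$$(S,x)\,R\,(S',y)\iff S=S'\text{ and }x\,R_S\,y.$$

**Lemma 5.1.** $R\le_B\mathbb R^{\mathbb N}/\ell_1$.

*Proof.* Assign to $(S,x)$ the following real coordinates:

(i) each number $1_S(i)$, repeated infinitely often;

(ii) for each $k$, the indicator vector of the element $x_k^{-1}\bar x_{k+1}$ of $H_k$;

(iii) for each $k$, the $0$–$1$ vector $h_k(x_{k+1})$, with its coordinate $(z,i)$ multiplied by $2^{-k}$ when $i\in S$ and $i\le k$.

Suppose that $S=S'$ and that, for some $\gamma\in\Gamma_S$, we have $y_k=\gamma x_k$ for all large $k$. Then the blocks (ii) eventually agree, and the blocks (iii) differ by $O(2^{-k})$ in $\ell_1$-norm. So the total difference is summable.

Conversely, suppose that the difference is summable. Then $S=S'$. For all large $k$, the blocks (ii) agree and the blocks (iii) differ by less than one in norm. The edge set $h_k(x_{k+1})+h_k(y_{k+1})$ then has at most $2^k$ edges $(z,i)$, all with $i\in S$ and $i\le k$. As in Lemma 2.1, it connects $\bar x_{k+1}$ to $\bar y_{k+1}$. Hence $\bar y_{k+1}=\gamma_k\bar x_{k+1}$, where $\gamma_k$ is a product of at most $2^k$ elements of these groups $C_i$.

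Agreement in (ii) gives $y_k=\gamma_kx_k$. Using this also for $k+1$, we get $\gamma_k^{-1}\gamma_{k+1}\in L_k$. By the choice of $L_k$, it follows that $\gamma_k=\gamma_{k+1}$ for all large $k$. So $x\,R_S\,y$. ∎

### Rigidity

The next proof is a version of Popa's spectral gap argument [Po].

**Lemma 5.2.** Let $S$ be infinite. If the restriction of $R_S$ to an $m$-conull Borel set reduces to $R_{S'}$, then $S\subseteq S'$.

*Proof.* We discard invariant null sets as needed. Let $f$ be the reduction; it is countable-to-one. Put $\Sigma=\Gamma_{S'}\times\Lambda$. Define the $\Sigma$-valued cocycle $\alpha$ by $f(g\cdot x)=\alpha(g,x)\cdot f(x)$, and let $c$ be its $\Gamma_{S'}$-component.

**Step 1.** Let $\Gamma_S$ act on $X\times\Sigma$ by $\gamma(x,g)=(\gamma x,\alpha(\gamma,x)g)$. This action is free and preserves the product of $m$ with counting measure. The map $(x,g)\mapsto g^{-1}\cdot f(x)$ is invariant and countable-to-one, so the action has a Borel transversal.

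The group $\Gamma_S$ is nonamenable. Apply the failure of Reiter's condition in each orbit and integrate over the transversal. This gives a finite $D\subseteq\Gamma_S$ and $\varepsilon>0$ such that
$$\sum_{\gamma\in D}\|\gamma\xi-\xi\|_1\ge\varepsilon\|\xi\|_1\qquad\text{for all }0\le\xi\in L^1(X\times\Sigma).\tag{7}$$

**Step 2.** Put $\Lambda_k=\bigoplus_{j\ge k}H_j$. We claim that for some $k$,
$$m\{x:c(\lambda,x)\ne1\}<1/3\qquad\text{for all }\lambda\in\Lambda_k.\tag{8}$$
Otherwise choose a counterexample $\lambda^{(k)}\in\Lambda_k$ for each $k$, and put $u_k(x)=c(\lambda^{(k)},x)$. Since the two factors commute,
$$u_k(\gamma x)=c(\gamma,\lambda^{(k)}\cdot x)\,u_k(x)\,c(\gamma,x)^{-1}.$$
As $\lambda^{(k)}\to1$ in the compact group $X$, we have $c(\gamma,\lambda^{(k)}\cdot x)=c(\gamma,x)$ outside a set whose measure tends to zero. Fix $0<t<\varepsilon/(6|D|)$. For large $k$, the function $u=u_k$ satisfies
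$$u(\gamma x)=c(\gamma,x)\,u(x)\,c(\gamma,x)^{-1}\qquad(\gamma\in D)$$
outside a set of measure $t$.

Let $\Sigma$ act on $\Omega=\Gamma_{S'}\setminus\{1\}$ by conjugation through its first factor. Nontrivial elements of $\Gamma_{S'}$ have cyclic centralizers, so the stabilizers are amenable. In each orbit, take a Følner sequence in one stabilizer and translate it by coset representatives. This gives probability vectors $\xi^n_z\in\ell^1(\Sigma)$, $z\in\Omega$, with $\|g\xi^n_z-\xi^n_{g\cdot z}\|_1\to0$ for all $g$ and $z$.

Set $\xi^n_1=0$ and $\xi^n(x,g)=\xi^n_{u(x)}(g)$. Then $\|\xi^n\|_1\ge1/3$. By dominated convergence, $\limsup_n\|\gamma\xi^n-\xi^n\|_1\le2t$ for $\gamma\in D$. This contradicts (7) and proves (8).

**Step 3.** Fix $k$ as in (8), and let $\Lambda_k$ act on $L^2(X\times\Gamma_{S'})$ through $c$. Let $\zeta$ be the vector of least norm in the closed convex hull of the orbit of $1_{X\times\{1\}}$. It is invariant and nonnegative, and it satisfies
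$$\sum_g\zeta(x,g)\le1,\qquad\int\zeta(x,1)\,dm\ge2/3.$$
So on a nonnull $\Lambda_k$-invariant set there is a unique $\beta(x)\in\Gamma_{S'}$ with $\zeta(x,\beta(x))>1/2$. Invariance gives $\beta(\lambda\cdot x)=c(\lambda,x)\beta(x)$ for $\lambda\in\Lambda_k$.

Modulo null sets, the domain of $\beta$ contains a cylinder $X'$ obtained by fixing the coordinates below $k$. Let $\Gamma_S\times\Lambda_k$ act on $X'$ by moving only the remaining coordinates. This action is free and measure preserving, its orbits lie in $R_S$-classes, and $\Lambda_k$ acts ergodically.

The map $f'(x)=\beta(x)^{-1}f(x)$ is a countable-to-one homomorphism from this action to $R_{S'}$. The $\Gamma_{S'}$-component $c'$ of its cocycle is trivial on $\Lambda_k$. By commutation, $c'(\gamma,\cdot)$ is $\Lambda_k$-invariant for each $\gamma\in\Gamma_S$. Hence $c'(\gamma,x)=\psi(\gamma)$ almost everywhere, for a homomorphism $\psi:\Gamma_S\to\Gamma_{S'}$.

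Suppose that $i\in S\setminus S'$. The group $\Gamma_{S'}$ has no element of order $p_i$, so $\ker\psi$ contains every conjugate of $C_i$. It therefore contains a copy of $C_i*C_i$ and is nonamenable. But $f'$ sends $\ker\psi$-orbits into $\Lambda$-orbits, contradicting (F1) and (F2). ∎

### Conclusion

We finish as Adams and Kechris do in [AK]. For $t\in2^{\mathbb N}$, put $S(t)=\{2n+t(n):n\in\mathbb N\}$. These sets are infinite and pairwise incomparable under inclusion. For a Borel set $A\subseteq2^{\mathbb N}$, let
$$A^*=\{0^\frown t:t\in A\}\cup\{(1,1,\dots)\},$$
and let $E^A$ be the restriction of $R$ to $\{S(t):t\in A^*\}\times X$. By Lemma 5.1, (F1) and (F2), we have $E_0<_B E^A<_B E_2$.

If $A\subseteq B$, the inclusion map reduces $E^A$ to $E^B$. Conversely, suppose that $E^A\le_M E^B$ and let $t\in A^*$. Then $R_{S(t)}$ reduces to $E^B$ on an $m$-conull set. By ergodicity, the first coordinate of the reduction is almost everywhere a constant $S(t')$, with $t'\in B^*$. Lemma 5.2 gives $S(t)\subseteq S(t')$, so $t=t'$. Hence $A\subseteq B$.

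Finally, a Borel quasi-order $\preceq$ on a Borel subset of $2^{\mathbb N}$ embeds into the Borel sets under inclusion by $u\mapsto\{t:t\preceq u\}$. This proves Theorem C. ∎
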